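# Typical small solutions of the nonlinear Schrödinger equation on the circle are almost periodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a KAM theorem for the nonlinear Schrödinger equation on the circle with no external parameters. It gives full-dimensional invariant tori on which $|u_j|\asymp\varepsilon\langle j\rangle^{-p}$ for every $j$, answering a question of Kuksin. We also prove that small Gaussian initial data of high but finite Sobolev regularity lie on full-dimensional invariant tori with probability close to one.

## 1. Introduction

Consider
$$i\partial_tu+\partial_x^2u=f(|u|^2)u,\qquad u=\sum_{j\in\mathbb Z}u_je^{ijx},\quad x\in\mathbb T=\mathbb R/2\pi\mathbb Z.\tag{NLS}$$
Here $f$ is a real entire function with $|f^{(d)}(0)|\le C^d$, $f(0)=0$ and $\beta:=f'(0)\ne0$. The cubic–quintic equation is an example.

Put $\langle j\rangle=1+|j|$ and $\mathcal X=\{u:\sum\langle j\rangle^2|u_j|<\infty\}$. Solutions are taken in $C(\mathbb R;\mathcal X)\cap C^1(\mathbb R;\ell^1)$. They are determined by their initial data because $\mathcal X$ is an algebra. Set
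$$A_j=\varepsilon\langle j\rangle^{-p},\qquad \mathcal Q=\prod_{j\in\mathbb Z}[0,A_j^2],\qquad c=1/2000.$$
Call a product probability measure on $\mathcal Q$ *regular* if each factor is either the Dirac mass at $0$, or has a density $\phi_j$ which is nonincreasing on an interval, vanishes outside it, and satisfies $x\phi_j(x)\le2$.

**Theorem A.** *There is an absolute constant $p_0$ with the following property. For $p\ge p_0$ and $0<\varepsilon\le\varepsilon_0(p,f)$ there is a Borel set $\mathcal G\subset\mathcal Q$ such that:*

1. *For each $\xi\in\mathcal G$, with support $\Sigma$, there are frequencies $\omega_j$ with $|\omega_j-j^2|\le\varepsilon$ and a continuous injective map $U_\xi:\mathbb T^\Sigma\to\mathcal X$ (product topology) such that $t\mapsto U_\xi(\theta+\omega t)$ solves (NLS) for every $\theta$, and*
$$\big|U_\xi(\theta)_j-\sqrt{\xi_j}\,e^{-i\theta_j}\big|\le\varepsilon^cA_j\qquad(j\in\mathbb Z).$$
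2. *Every regular measure $\mathbb P$ satisfies $\mathbb P(\mathcal G)\ge1-\varepsilon^c$. If infinitely many of its factors have densities, then $(\omega_j)_{j\in\Sigma}$ is rationally independent for $\mathbb P$-almost every $\xi\in\mathcal G$.*

Taking $\xi_j$ uniform on $[A_j^2/2,A_j^2]$ gives the following.

**Corollary.** *For $p\ge p_0$ and small $\varepsilon$, (NLS) has nonresonant invariant tori on which*
$$\tfrac12\varepsilon\langle j\rangle^{-p}\le|u_j|\le2\varepsilon\langle j\rangle^{-p}\qquad\text{for all }j\in\mathbb Z.$$

**Theorem B.** *Let $\nu\ge p_0+1$, $0<\alpha\le\alpha_0(\nu,f)$, and*
$$u(0)=\alpha\sum_j\langle j\rangle^{-\nu}g_je^{ijx},$$
*where the $g_j$ are independent standard complex Gaussians. With probability at least $1-\alpha^c$, $u(0)$ lies on a torus $U_\xi(\mathbb T^{\mathbb Z})$ with rationally independent frequencies. The solution is then global, almost periodic, and dense in this torus, and*
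$$\sup_{t\in\mathbb R}\big||u_j(t)|-|u_j(0)|\big|\le\alpha^{1+c}\langle j\rangle^{1/4-\nu}\qquad(j\in\mathbb Z).$$

### Previous results

Kuksin [15, Problem 7.1] asked whether Hamiltonian PDEs have full-dimensional KAM tori whose actions decay like a power.

*With a convolution potential supplying infinitely many parameters.* Bourgain [11] constructed full-dimensional tori with actions $e^{-\sqrt{|j|}}$. The slowest decay known was $e^{-\log^\sigma|j|}$ with $\sigma>2$, due to Cong [12]. Biasco, Massetti and Procesi [8, 9] reached finite regularity, but on a sparse set of modes. Biasco, Corsi, Gentile and Procesi [7] showed that a large set of Gevrey data is almost periodic for most potentials. Tong and Li [19] constructed special Diophantine potentials for which tori with power decay fail to persist. So Bourgain's Diophantine condition alone cannot settle the question.

*Without parameters.* Kuksin and Pöschel [16] constructed finite-dimensional tori. Bernier, Grébert and Robert [5] constructed infinite-dimensional tori on sparse sets of modes. Bernier and Procesi [6] recently obtained full-dimensional tori, with super-exponentially decaying actions. They note that their tori are not expected to satisfy two-sided bounds as in the Corollary. They also note that stability of typical data for all time is open. For typical data only long finite times were known [10, 4, 17].

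To our knowledge the Corollary is new for non-integrable NLS even if one allows external parameters. Theorem B appears to be the first result in which invariant tori of a non-integrable Hamiltonian PDE without parameters have positive Gaussian measure. Our $p_0$ is very large and is not optimized. Like [5], and unlike [6], we need $f$ to be entire.

### Method

In [8], sparsity leaves so few small divisors that very strong nonresonance conditions hold with high probability. The few indices outside the sparse set are counted using momentum and the dispersion relation.

Here the sparsity lies not in the *modes* but in the *Fourier coefficients of the Hamiltonian*, which we measure in $\ell^s$ with $s<1$. Poisson brackets preserve this kind of sparsity. If each coefficient is resonant with probability at most $\eta$, then the resonant part is typically smaller than the whole by a factor of about $\eta^{1/s}$. We simply leave it in the error term. No Diophantine condition is imposed, and no spatial decay is lost.

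Fractional moments come from localization theory [1, 14], and are used for one normal form step in [19]. We also use Arnold's localization in action space [2], the successive opening of modes [18, 5], supremum norms on coefficients [13, 5], and Wick ordering [3, 5]. Our twist estimate ends with a Hilbert-type inequality, as does the one in [6]. Section 7 uses Tzvetkov's approach to quasi-invariance [20]. No result from these papers is assumed.

## 2. Setting

### Scales

Let $s=1/90$. Let $q\ge100$ be an absolute constant chosen below, and put $p_0=4q^2$. Define
$$\rho_0=\varepsilon^2,\quad\delta_n=\rho_n^{1/2000},\quad\rho_n'=\rho_n\delta_n^{72},\quad\gamma_n=\rho_n\delta_n^{76},\quad\rho_{n+1}=\rho_n\delta_n^{80},$$
$$N_n=\rho_n^{-1/(2p)},\quad\Lambda_n=\rho_n^{-1/q},\quad r_n=\Lambda_n\sqrt{\rho_n},\quad\sigma_n=1+\tfrac1{n+2},\quad h_n=\tfrac{10^{-3}}{(n+2)^2}.$$
We usually drop the index $n$ and write $+$ for $n+1$. Note that $\delta_+=\delta^{26/25}$, that $N_+^{2q}\le\Lambda^{1/3}$, and that $A_j^2>\rho$ implies $\langle j\rangle<N$. Also
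$$\sum_j\langle j\rangle^m\min(\sqrt\rho,A_j)\le CN^{m+1}\sqrt\rho\qquad(0\le m\le3).\tag{1}$$

Constants $C$ may depend on $p,q,f$. For small $\varepsilon$, any factor $C(n+2)^C$ is at most $N_n$, for all $n$.

We write $a\lessapprox b$ if $a\le\Lambda^\kappa b$ with $\kappa$ an absolute constant **independent of $q$**. Only finitely many values of $\kappa$ occur. We fix $q$ so large that in every instance
$$a\lessapprox b\quad\Longrightarrow\quad a\le\delta^{-1/100}b.\tag{2}$$

### Cells

Define partitions of $[0,\rho_0]$, starting from $\Pi_0=\{[0,\rho_0]\}$. Obtain $\Pi_n'$ from $\Pi_n$ by splitting $[0,\rho]$ into $[0,\rho_+]$, $(\rho_+,\rho']$ and $(\rho',\rho]$. Obtain $\Pi_{n+1}$ by cutting each interval of $\Pi_n'$, except $[0,\rho_+]$, into half-open intervals with lengths in $[\rho_+/(2\Lambda_+),\rho_+/\Lambda_+]$.

An *$n$-cell* is a nonempty set $\mathcal C=\mathcal Q\cap\prod J_j$ with $J_j\in\Pi_n$. *Intermediate cells* $\mathcal C'$ are defined in the same way from $\Pi_n'$. Cells are convex, and there are finitely many at each level. The $(n+1)$-cells inside $\mathcal C$ are its *children*. Put
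$$T=\{j:\xi_j>\rho\},\qquad T'=\{j:\xi_j>\rho'\},\qquad T_+=\{j:\xi_j>\rho_+\}.$$
The set $T$ is constant on $\mathcal C$, and all three sets are constant on $\mathcal C'$. In each $n$-cell choose a *centre* $\xi^\circ$ supported in $T$, and put $\mu^\circ=\sum\xi_j^\circ$.

### Coordinates

Fix an $n$-cell. For $j\in T$ write $u_j=\sqrt{I_j}e^{-i\theta_j}$. A *leg* is a pair $x=(j,\pm)$ with $j\notin T$, and its *size* is $\langle x\rangle=\langle j\rangle$. The legs $(j,+)$ and $(j,-)$ are *conjugate*. Put $z_{(j,+)}=u_j$, $z_{(j,-)}=\bar u_j$, $I_j=z_{(j,+)}z_{(j,-)}$, and $\|z\|=\sum\langle x\rangle^2|z_x|$.

We complexify these variables and use the *scaled norm*
$$\max\big(|\theta|_\infty,\ 8|I_T|_\infty/\rho,\ \|z\|/r\big).$$
For $\sigma\le2$, let $\mathcal D_\sigma$ be the open complex $\sigma/4$-neighbourhood of the *central torus* $\{\theta\text{ real},\ I_T=\xi^\circ,\ z=0\}$. Let
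$$\mathcal O_\sigma=\{(I_T,\mu):|I_T-\xi^\circ|_\infty<\sigma\rho/8,\ |\mu-\mu^\circ|<\sigma r^2\}.$$
The mass $M=\sum_{j\in\mathbb Z}I_j$ satisfies $(I_T,M)\in\mathcal O_{1/2}$ on $\mathcal D_2$.

The domains of a child lie inside those of its parent: $\mathcal D^+_\sigma\subset\mathcal D_\sigma$ for $1\le\sigma\le2$, and $\mathcal O_2^+$ projects into $\mathcal O_{1/4}$. Indeed, on these sets the old actions are within $2\rho/\Lambda$ of $\xi^\circ$, the old $z$ has norm at most $CN_+^3\sqrt\rho+r_+$, and the two values of $\mu^\circ$ differ by at most $CN_+\rho$. The same bounds show:
$$\text{real points of }\mathcal D_2^+\text{ are within }\Lambda^{-1/2}\text{ of the parent's central torus.}\tag{3}$$

### Series and norms

A *monomial* $\mathfrak m=(k,\mathbf x)$, with $k\in\mathbb Z^T$ and $\mathbf x=(x_1,\dots,x_d)$, stands for $e^{-ik\cdot\theta}z_{x_1}\cdots z_{x_d}$. For integer vectors, $|\cdot|$ is the $\ell^1$ norm. Put $\deg\mathfrak m=1+|k|+d$. The *charge* $\ell$ of $\mathfrak m$ is $k$ plus the sum of $\pm\mathbf e_j$ over its legs $(j,\pm)$. Its *energy* is $E=\sum j^2\ell_j$.

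We only use monomials with $\sum\ell_j=\sum j\ell_j=0$. This has three consequences.

* **(M1)** Any leg is determined by $k$ and the other legs.
* **(M2)** The size of a leg is at most $\sum_{i\in T}\langle i\rangle|k_i|$ plus the sum of the sizes of the other legs.
* **(M3)** If $\ell\ne0$ then $|\ell|\ge4$. If $|\ell|=4$ then $|E|\ge2$, since $\ell=\mathbf e_a+\mathbf e_b-\mathbf e_{a'}-\mathbf e_{b'}$ has $E=-2(a-a')(b-a')$.

A *series* is a sum $F=\sum F_{k,\mathbf x}(I_T,\mu)\,\mathfrak m$ whose coefficients are holomorphic and symmetric in the legs. It is *integrable* if all its charges vanish. The terms with a given $(k,d)$ form a *block*. We write $\widehat F$ for the series with each coefficient multiplied by $1+|E|$.

A series defines a function on phase space by setting $\mu=M$. All series commute with $M$, so the Poisson bracket
$$\operatorname{ad}_SF=\{F,S\}=\sum_{j\in T}(F_{\theta_j}S_{I_j}-F_{I_j}S_{\theta_j})-i\sum_{j\notin T}(F_{u_j}S_{\bar u_j}-F_{\bar u_j}S_{u_j})$$
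can be computed with $\mu$ held fixed. Charges add under the bracket. An affine Hamiltonian $D=\text{const}+\sum\eta_jI_j+\eta_*\mu$ has *frequencies* $\omega_j=\eta_j+\eta_*$, and $\{D,\mathfrak m\}=i(\omega\cdot\ell)\mathfrak m$. All truncations below respect complex conjugation, so real Hamiltonians stay real.

We use two weights. Let $x_1^*\ge x_2^*\ge\cdots$ be the sizes of the legs of $\mathfrak m$, continued by ones. Put
$$\varphi(\mathfrak m)=\Big(\frac{(x_1^*)^2x_3^*}{\prod_ix_i^*}\Big)^q.$$
Using (M2) for the last inequality, we have
$$\varphi\ge1\ \text{ if }d\le3,\qquad\varphi\le1\ \text{ if }\ell=0,\qquad\varphi\le(N\deg\mathfrak m/x_4^*)^q.\tag{4}$$

Call $j\notin T$ *simple* in $\mathfrak m$ if $(j,+)$ and $(j,-)$ each occur exactly once. For such $j$ put
$$\lambda_j(\mathfrak m)=1+\sum_{i\in T}\langle i\rangle|k_i|+{\sum}'\langle x\rangle,$$
where $\sum'$ runs over the legs not at $j$, with the two largest omitted (all of them, if there are fewer than two). Define
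$$W(\mathfrak m)=\max\Big(1,\ \max_{j\text{ simple}}\frac{\langle j\rangle}{\lambda_j^2+|E|}\Big),\qquad V=W\varphi.$$

For $w\in\{W,V\}$ and $1\le\sigma\le2$, set
$$[F]_{k,d}=e^{\sigma(|k|+d)}r^d\sup_{\mathbf x}\Big(w(k,\mathbf x)\sup_{\mathcal O_\sigma}|F_{k,\mathbf x}|\Big),\qquad\|F\|_{w,\sigma}=\Big(\sum_{k,d}[F]_{k,d}^s\Big)^{1/s}.$$
This is a complete quasi-norm whose $s$-th power is subadditive. It dominates $|F|_{w,\sigma}:=\sum[F]_{k,d}$, and deleting monomials does not increase it. Multiplying coefficients by $(\deg\mathfrak m)^C$ costs a factor $\lessapprox1$ if $\sigma$ is lowered by $h$.

## 3. Basic estimates

The first lemma extends the count of two normal sites in [8, Appendix B].

**Lemma 1.** *Take at most three pairs $(j_a,\iota_a)\in\mathbb Z\times\{\pm1\}$, no two of them conjugate. Put $\pi=\sum\iota_aj_a$ and $e=\sum\iota_aj_a^2$. Then $\max|j_a|\le2\pi^2+|e|$.*

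*Proof.* If all signs agree, then $|j_a|\le|e|$. For two pairs of opposite sign, $|j_1-j_2|=|\pi|\ne0$ and $|j_1+j_2|\le|e|$. Otherwise we may assume that the signs are $(+,+,-)$. Then
$$\pi^2-e=2(j_1-j_3)(j_2-j_3).$$
Both differences are nonzero integers, so each has modulus at most $(\pi^2+|e|)/2$. Each $j_a$ equals $\pi$ minus one or both of them. ∎

**Lemma 2.** *Let $\mathfrak m$ be the product of $\mathfrak m_1$ and $\mathfrak m_2$, possibly with one leg of $\mathfrak m_1$ and a conjugate leg of $\mathfrak m_2$ deleted. For $w\in\{W,V\}$,*
$$w(\mathfrak m)\le C(N\deg\mathfrak m_2)^2(1+|E_2|)\,w(\mathfrak m_1)w(\mathfrak m_2).$$

*Proof.* We first show that $\varphi(\mathfrak m)\le\varphi(\mathfrak m_1)\varphi(\mathfrak m_2)$. Adding dummy legs of size one, we may assume that $\mathfrak m$ has at least three legs and that a pair of size $l$ is deleted. Let $a_i,b_i,c_i$ be the ordered sizes in $\mathfrak m_1,\mathfrak m_2,\mathfrak m$. We need
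$$c_1^2c_3l^2\le a_1^2a_3b_1^2b_3.$$
By symmetry, assume that the largest leg of $\mathfrak m$ comes from $\mathfrak m_1$, so $a_1\ge c_1$. If all three largest legs do, then $a_3\ge c_3$ and $b_1\ge l$. Otherwise $b_1\ge\max(c_3,l)$. In that case also $a_3b_3\ge\min(c_3,l)$, because one factor contains two of the three largest legs and a deleted leg. The inequality follows in both cases.

It remains to treat $W$. Let $j$ be simple in $\mathfrak m$, and put $\lambda=\lambda_j(\mathfrak m)$. Call the legs counted in $\lambda$ *small*, and call the two omitted legs *marked*. Put
$$\lambda'=\lambda+2N|k_2|,\qquad\Gamma=\lambda'^2+|E_1|+|E_2|.$$
Since $E=E_1+E_2$, we have $\Gamma\le C(N\deg\mathfrak m_2)^2(1+|E_2|)(\lambda^2+|E|)$. So it suffices to prove that $\langle j\rangle\le4\Gamma\max_aW(\mathfrak m_a)$. We may assume $\langle j\rangle>4\Gamma$.

In each factor, the legs that are not small have total momentum at most $\lambda'$ and total energy at most $\Gamma$, in modulus. One factor has at most one marked leg. After cancelling conjugate pairs, it has at most three legs that are not small. By Lemma 1, none of these is at $j$. So this factor has charge zero at $j$, and hence so does the other.

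If the deleted legs are at $j$, it follows that $j$ is simple in both factors, with $\lambda_j(\mathfrak m_a)\le\lambda'$.

Otherwise one factor $\mathfrak m_a$ contains both legs at $j$, and $j$ is simple in it. Again $\lambda_j(\mathfrak m_a)\le\lambda'$, unless $\mathfrak m_a$ contains two marked legs and a deleted leg. In that case (M2), applied to the other factor, bounds the size of the deleted leg by $\lambda'$. Then $\lambda_j(\mathfrak m_a)\le2\lambda'$.

In every case $W(\mathfrak m_a)\ge\langle j\rangle/(4\Gamma)$. ∎

**Lemma 3.** *For $w\in\{W,V\}$, $m\ge1$ and $1+h\le\sigma\le2$,*
$$\|\operatorname{ad}_S^mF\|_{w,\sigma-h}\le m!\,\big(\Lambda\rho^{-1}\|\widehat S\|_{w,\sigma}\big)^m\|F\|_{w,\sigma}.$$

*Proof.* Consider the bracket of two blocks $(k_1,d_1)$ and $(k_2,d_2)$. The terms with $j\in T$ produce $|k_1|$ times an action derivative of $S$, or $|k_2|$ times an action derivative of $F$. The other terms produce a factor $d_1d_2$ and remove two legs, which costs $r^{-2}\le\rho^{-1}$. By (M1) there is no sum over the deleted leg. Symmetrizing does not increase the weighted supremum.

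Thus Lemma 2, Cauchy's estimate and $ye^{-\tau y}\le1/\tau$ give, for $1\le\sigma'-\tau<\sigma'\le\sigma-h/2$,
$$|\{F,S\}|_{w,\sigma'-\tau}\le\frac{CN^2}{\tau h^3\rho}\,|F|_{w,\sigma'}|\widehat S|_{w,\sigma}.$$
Apply this $m$ times, with $\tau=h/(2m)$, to single blocks $F_0$ of $F$ and $S_1,\dots,S_m$ of $S$. Their iterated bracket has only one Fourier index, hence at most $m+1$ blocks. Its quasi-norm is therefore at most
$$(m+1)^{1/s}\big(CmN^2h^{-4}\rho^{-1}\big)^m\|F_0\|\prod_a\|\widehat S_a\|.$$
Sum the $s$-th powers over all choices of blocks, and use $m^m\le e^mm!$. ∎

Let $\mathcal K=\{u:|u_j|\le2A_j\text{ for all }j\}$. This is a compact subset of $\mathcal X$.

**Lemma 4.** *If $\|F\|_{W,1}<\infty$, the Hamiltonian vector field $X_F$ is holomorphic on $\mathcal D_2$, with scaled norm $\lessapprox\rho^{-1}\|F\|_{W,1}$. At real points of $\mathcal D_2\cap\mathcal K$, its $u_j$-component is $\lessapprox\rho^{-1}\|F\|_{W,1}A_j$ in modulus.*

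*Proof.* On $\mathcal D_2$ each block has a spare factor $e^{-(|k|+d)/2}$, which absorbs any fixed power of the degree. With Cauchy's estimate this gives
$$|F_{\theta_j}|+\rho|F_{I_j}|+r^2|F_\mu|\le C\|F\|\qquad(j\in T).$$
In $\sum_y\langle y\rangle^2|\partial F/\partial z_y|$, the leg $y$ is determined by $k$ and the other legs $x_i$. By (M2), $\langle y\rangle\le N\deg\mathfrak m\prod\langle x_i\rangle$. So the sum is at most $CN^2\|F\|/r$. The substitution $\mu=M$ adds the rotation $F_\mu X_M$, which obeys both claimed bounds. This proves the first assertion, and the second for $j\in T$.

Now consider a monomial with a leg at $j\notin T$. By (M2) there is a site $i$ with $A_i\le(\deg\mathfrak m)^pA_j$ which either has $k_i\ne0$ or carries another leg. In the first case $A_i>\sqrt\rho$, so $1\le(\deg\mathfrak m)^pA_j/\sqrt\rho$. These terms contribute at most $C\|F\|A_j/(r\sqrt\rho)$. In the second case, bound that leg by $2(\deg\mathfrak m)^pA_j$; by (M1) it need not be summed over. These terms contribute at most $C\|F\|A_j/r^2$. ∎

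An integrable series $Z$ is a function of $(I_j)_{j\in\mathbb Z}$ and $\mu$. We write $\nabla Z(\xi)$ and $\nabla^2Z(\xi)$ for its partial derivatives in these variables at $(\xi,\sum\xi_j)$. We index $\mu$ by $*$, and put $\langle*\rangle=1$.

**Lemma 5.** *For integrable $Z$ and $\xi\in\mathcal C$,*
$$|\nabla Z(\xi)|_\infty\le C\rho^{-1}\|Z\|_{W,1},\qquad\|\nabla^2Z(\xi)\|_{\ell^2\to\ell^2}\lessapprox\rho^{-2}\|Z\|_{W,1}.$$

*Proof.* By (1), the point with $z_{(j,\pm)}=\sqrt{\xi_j}$ and $I_T=\xi_T$ lies in $\mathcal D_1$. For $j\notin T$, the derivative $\partial_{I_j}$ is majorized term by term by $\partial_{u_j}\partial_{\bar u_j}$. As in Lemma 4, first derivatives are at most $C\|Z\|/\rho$ and second derivatives are at most $C\|Z\|/\rho^2$.

Consider an entry $(i,j)$ with $i\ne j$ and $j\notin T$. Let $x_a$ be the legs of a monomial that remain after differentiation. Then
$$W\ge\frac{\langle j\rangle}{(1+\sum\langle x_a\rangle)^2}\ge\frac{\langle j\rangle}{(\deg\mathfrak m)^2\prod\langle x_a\rangle^2}.$$
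If $j$ is simple, this follows from the definition of $W$. Otherwise some $x_a$ is at $j$, and it follows from $W\ge1$. The factors $\langle x_a\rangle^2$ are absorbed by $\|z\|$, so the entry gains a factor $\langle j\rangle^{-1}$.

Indices in $T\cup\{*\}$ have size at most $N$. Hence every off-diagonal entry is at most
$$CN\rho^{-2}\|Z\|\big/\max(\langle i\rangle,\langle j\rangle).$$
The kernel $1/\max(\langle i\rangle,\langle j\rangle)$ is bounded on $\ell^2$, by Schur's test with the sequence $\langle j\rangle^{-1/2}$. ∎

To pass to a child, we substitute $u_j=\sqrt{I_j}e^{-i\theta_j}$ for $j\in T_+\setminus T$. This preserves charges. We denote the child's norms by $\|\cdot\|^+$.

**Lemma 6.** *Fix $\sigma$, $w\in\{W,V\}$, and cells $\mathcal C_+\subset\mathcal C'\subset\mathcal C$.*

* *(a) $\|F\|_w^+\lessapprox\|F\|_w$. This remains true if each block norm is replaced by its maximum over all children in $\mathcal C'$.*
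* *(b) The part of $F$ with at least four legs after the substitution has norm $\lessapprox(\rho_+/\rho)^2\|F\|_w$.*
* *(c) The part with $\sum_{j\notin T'}|\ell_j|\ge5$ has norm $\lessapprox(\rho'/\rho)^{5/2}\|F\|_w$.*
* *(d) Let $Z$ be integrable, and let $Z'$ be $Z$ minus its affine Taylor polynomial in all the actions and $\mu$ at the child's centre. Then $\|Z'\|_W^+\lessapprox(\rho_+/\rho)^2\|Z\|_W$.*

*Proof.* Suppose that $b$ legs are substituted. Then $\varphi$ grows by a factor at most $N_+^{qb}$. A site that is simple afterwards was simple before, and $\lambda_j\le\lambda_j^++bN_+\le(2N_+)^b\lambda_j^+$. So $w$ grows by a factor at most $(2N_+)^{(q+2)b}$.

Split the legs of a block into $b_1$ legs in $T'\setminus T$, $b_2$ legs in $T_+\setminus T'$, and $b_3$ other legs. The multinomial coefficient is at most $3^d$. There are at most $(4N_+)^{b_1+b_2}$ choices of the substituted legs, and each choice gives a single new block. The two kinds of substituted actions have modulus at most $2\rho$ and $2\rho'$, for every child in $\mathcal C'$. The quantity $|k|+d$ does not increase. Therefore
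$$(\|F\|_w^+)^s\le\|F\|_w^s\sum_{b_1,b_2,b_3\ge0}\big(\alpha_1^{b_1}\alpha_2^{b_2}\alpha_3^{b_3}\big)^s,$$
where
$$\alpha_1=3\sqrt2\,(4N_+)^{1/s}(2N_+)^{q+2}/\Lambda,\qquad\alpha_2=\alpha_1\sqrt{\rho'/\rho},\qquad\alpha_3=3r_+/r\lessapprox\sqrt{\rho_+/\rho}.$$
All three numbers are at most $1/2$, which proves (a). Restricting the sum to $b_3\ge4$ proves (b). Restricting it to $b_2+b_3\ge5$ proves (c).

In (d) no square roots occur. So the same estimates hold on the larger polydisc about the new centre, with radius $\rho/16$ in the actions and $r^2/2$ in $\mu$. The radii of $\mathcal O_2^+$ are smaller than these by a factor $\lessapprox\rho_+/\rho$.

From the block with no legs we subtract the affine part, and Schwarz's lemma gains this factor twice. From the coefficients of the block with two legs we subtract their central values. This gains the factor once, and $\alpha_3^2$ gains it again. The other blocks are covered by (b). ∎

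## 4. The iteration

The Hamiltonian of (NLS) is
$$H=\sum j^2|u_j|^2+\int\sum_{d\ge2}f_d|u|^{2d}\,\frac{dx}{2\pi},\qquad f_d=\frac{f^{(d-1)}(0)}{d!}.$$
Let $\mathsf A$ be the diagonal matrix with entries $-\beta$ at every $j\in\mathbb Z$ and $2\beta$ at $*$.

We will select *good* cells inductively. On each good $n$-cell we construct a map $\Psi_n=\Phi_0\circ\dots\circ\Phi_n$, holomorphic on $\mathcal D_{\sigma_n}$, such that
$$H\circ\Psi_n=D+Z+P.$$
Here $D$ is affine with frequencies $\omega^{(n)}$, $Z$ is integrable, and $P$ has no terms of charge zero. At $\sigma=\sigma_n$ they satisfy
$$\|Z\|_W,\ \|P\|_W\le\rho^2/\delta,\qquad\|P\|_V\le\rho^{11/5},\qquad\sup_{\mathcal C}\|\nabla^2Z-\mathsf A\|\le\sum_{m\le n}\delta_m.\tag{5}$$
The map $\Phi_n$ is the time-one map of a real series $S$, depending on the $n$-cell, with
$$\|\widehat S\|_W\le\rho\delta^2.\tag{6}$$

Each use of Lemma 3, and each absorption of a power of the degree, lowers $\sigma$ by $h$. Level $n$ uses fewer than $1000$ such losses, and $\sigma_{n-1}-\sigma_n\ge1000h_n$, where $\sigma_{-1}=2$. We therefore omit $\sigma$.

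### Consequences of (6)

By Lemma 4 and (2), $X_S$ has scaled norm at most $\delta^{3/2}$. Its flow maps $\mathcal D_{\sigma_n}$ into $\mathcal D_{\sigma_n+h_n}$ for complex times of modulus at most $2$. Taylor expansion in time gives $F\circ\Phi_n=\sum\operatorname{ad}_S^mF/m!$. This also applies to affine $F$ with coefficients $O(\langle j\rangle^2)$, since such an $F$ is holomorphic on our domains.

On real points, $\Phi_n$ is an injective symplectic local diffeomorphism of $\mathcal X$, and
$$\big||\Phi_n(u)_j|^2-|u_j|^2\big|\le2r^2\delta^{3/2}\le\rho\delta/4.\tag{7}$$
Suppose in addition that $|u_j|\le\frac32A_j$ for all $j$. Picard iteration and the second part of Lemma 4 then show that the trajectory stays in $\mathcal K$, and that
$$|\Phi_n(u)_j-u_j|\le\delta^{3/2}A_j.\tag{8}$$

### Level zero

The only $0$-cell is $\mathcal Q$, and it has $T=\emptyset$. We declare it good. Put
$$G(u,\bar u,m)=\sum_{d\ge2}f_d\sum_{a=0}^d\binom da^2a!\,m^a(u\bar u)^{d-a},\qquad\mathcal N=\int G\big(u,\bar u,\mu-M(u)\big)\frac{dx}{2\pi}.$$
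At $\mu=M$, the series $\mathcal N$ equals the nonlinear part of $H$.

Since $\partial_mG=\partial_u\partial_{\bar u}G$, the derivative $\partial_{u_j}\partial_{\bar u_j}\mathcal N$ vanishes at $u_j=\bar u_j=0$. So no monomial of $\mathcal N$ has a simple site, and $W=1$ on all its monomials.

The symmetric coefficients of $M^a\int|u|^{2b}\frac{dx}{2\pi}$ are at most $1$, and $|f_d|\le C^d/d!$. By (M2), $\varphi\le(\deg\mathfrak m)^q$. Hence the $d$-th term of $\mathcal N$ has both norms at most $(Cr^2)^d$. The term $d=2$ is $Z_4+P_4$, where
$$Z_4=\beta\mu^2-\frac\beta2\sum_jI_j^2$$
and all charges in $P_4$ have $|\ell|=4$.

Let $D=\sum j^2I_j$. By (M3) we can solve $\{D,S\}=-P_4$ with $\|\widehat S\|_w\lessapprox\rho^2$ for both weights. Lemma 3 gives $H\circ\Phi_0=D+Z_4+R$ with $\|R\|_w\lessapprox\rho^3$. Let $Z$ be $Z_4$ plus the integrable part of $R$, and let $P$ be the rest of $R$. Since $\nabla^2Z_4=\mathsf A$, Lemma 5 and (2) give (5) and (6).

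### The inductive step

Let $\mathcal C$ be good and let $\mathcal C_+$ be a child. All norms in this step are those of the child.

Write $D+Z=D_++Z'$ as in Lemma 6(d). By Lemma 5, the frequencies $\omega^+$ of $D_+$ satisfy
$$|\omega^+-\omega^{(n)}|_\infty\le C\rho/\delta.\tag{9}$$
Summing over the levels gives $|\omega_j^+-j^2|\le\varepsilon$. Lemma 6 and (4) give
$$\|Z'\|_V\le\|Z'\|_W\lessapprox\rho_+^2/\delta,\qquad\|P\|_V\lessapprox\rho^{11/5},\qquad\|P\|_W\lessapprox\rho_+^2/\delta.\tag{10}$$
For the last bound, use Lemma 6(b) on the terms with at least four legs. On the other terms use $W\le V$ and $\rho^{11/5}\le\rho_+^2$.

Split $P=P^{\rm res}+P^{\rm nr}$, where $P^{\rm res}$ consists of the terms with $|\omega^+\cdot\ell|<\gamma$. **Declare the child good if**
$$\|P^{\rm res}\|_{V,\,\sigma_n-h_+}\le\rho^{11/5}\delta^{178}.\tag{11}$$

**Proposition 7.** *On a good child, (5) and (6) hold at level $n+1$.*

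*Proof.* Let $\mathcal L=\{D_+,\cdot\}$. Define
$$F_0=-P^{\rm nr},\qquad S_a=\mathcal L^{-1}F_a,\qquad F_{a+1}=-\{Z',S_a\},\qquad S=\sum_{a=0}^{59}S_a.$$
Brackets with $Z'$ preserve charges, so every divisor has modulus at least $\gamma$. Since $|E|\le|\omega^+\cdot\ell|+|\ell|$, we have $(1+|E|)/|\omega^+\cdot\ell|\le2\deg\mathfrak m/\gamma$.

Lemma 3, (10) and $\rho_+/\gamma=\delta^4$ now give, for both weights,
$$\|\widehat S_a\|_w\lessapprox\|F_a\|_w/\gamma,\qquad\|F_{a+1}\|_w\lessapprox\delta^3\|F_a\|_w.$$
It follows that
$$\|F_{60}\|_w\lessapprox\delta^{180}\|P\|_w,\qquad\|\widehat S\|_W\lessapprox\rho_+\delta^3,\qquad\|\widehat S\|_V\lessapprox\rho_+\delta^{244}.$$
In particular (6) holds.

By construction $\{D_++Z',S\}=-P^{\rm nr}-F_{60}$. So the new Hamiltonian is
$$D_++Z'+P^{\rm res}-F_{60}+R,\qquad R=\sum_{m\ge1}\operatorname{ad}_S^m\Big(\frac P{m!}-\frac{P^{\rm nr}+F_{60}}{(m+1)!}\Big).$$
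By Lemma 3,
$$\|R\|_W\lessapprox\rho_+^2\delta^2,\qquad\|R\|_V\lessapprox\rho^{11/5}\delta^{244}.$$
Let $Z_+$ be $Z'$ plus the integrable part of $R$, and let $P_+$ collect the terms of nonzero charge. We check (5), using (2).

* Both $W$-norms are $\lessapprox\rho_+^2/\delta$, hence at most $\rho_+^2/\delta_+$.
* By (11), $\|P_+\|_V\le C\rho^{11/5}\delta^{178}\le\rho^{11/5}\delta^{176}=\rho_+^{11/5}$.
* By Lemma 5, $\|\nabla^2Z_+-\nabla^2Z\|\lessapprox\delta^2$ on $\mathcal C_+$, so this difference is at most $\delta_+$. ∎

## 5. Most children are good

Fix a regular measure $\mathbb P$. Condition on an intermediate cell $\mathcal C'$ of positive probability. The coordinates remain independent. For $j\in T'$ let $B_j$ be the supremum of the conditional density of $\xi_j$, and put $B(\mathcal C')=\sum_{j\in T'}B_j$.

**Lemma 8.** *We have $\mathbb EB\le10N_+/\rho'$. If $v$ is a real vector supported in $T'$, and $\chi$ is a $C^1$ function of finitely many coordinates with $|\partial_v\chi|\ge a>0$ on $\mathcal C'$, then*
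$$\mathbb P\big(|\chi|\le t\mid\mathcal C'\big)\le2t|v|_\infty B(\mathcal C')/a.$$

*Proof.* We have $\mathbb EB\le\sum_j\sum_J\sup_J\phi_j$, where $\langle j\rangle\le N_+$ and $J$ runs over the intervals of $\Pi_n'$ above $\rho'$. These intervals have length at least $\rho'$. The first two that meet the support of $\phi_j$ contribute at most $2/\rho'$ each. By monotonicity, each later one contributes at most $1/\rho'$ times the probability of its predecessor. So the inner sum is at most $5/\rho'$.

For the second claim, fix the coordinates outside $T'$. Suppose first that the others are uniform on a box with sides $b_j$. Each line $y+\tau v$ meets $\{|\chi|\le t\}$ in a $\tau$-interval of length at most $2t/a$. Integrating over the faces through which these lines enter the box bounds the probability by $(2t/a)\sum|v_j|/b_j$.

A nonincreasing density on an interval is a mixture of uniform densities with a common left endpoint. In this mixture the mean of $1/b_j$ is $B_j$. Averaging proves the claim. ∎

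Let $\mathcal C'$ lie in a good cell. For a finitely supported vector $v$, write $\tilde v=(v,\sum v_j)\in\ell^2(\mathbb Z\cup\{*\})$. For $\xi\in\mathcal C'$ define
$$\chi_\ell(\xi)=\tilde\ell\cdot\nabla(D+Z)(\xi\mathbf 1_{T_+}).$$
The point $\xi\mathbf 1_{T_+}$ is within $\rho_+$, in $\ell^1$, of the centre of the child containing $\xi$. By the Hessian bound in (5), for $v$ supported in $T'$,
$$|\chi_\ell(\xi)-\omega^+\cdot\ell|\le|\ell|\gamma,\qquad|\partial_v\chi_\ell-\tilde\ell\cdot\mathsf A\tilde v|\le2\delta_0|\tilde\ell|_2|\tilde v|_2.\tag{12}$$

**Proposition 9.** *The probability that the $n$-cell of $\xi$ is good and its $(n+1)$-cell is not good is at most $\delta_n$.*

*Proof.* Fix $\mathcal C'$ inside a good cell. In the coordinates of its children, split $P=P_1+P_2+P_3$ as follows:

* $P_1$ contains the terms with $\sum_{j\notin T'}|\ell_j|\ge5$;
* $P_2$ contains the remaining terms with $x_4^*>\Lambda$;
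* $P_3$ contains the rest.

Lemma 6(c) gives $\|P_1\|_V\lessapprox\rho^{11/5}\delta^{180}$. By (4), $\|P_2\|_V\lessapprox\Lambda^{-q}\|P\|_W\lessapprox\rho^3/\delta$. So (11) holds whenever
$$\|P_3^{\rm res}\|_V\le\rho^{11/5}\delta^{180}.\tag{13}$$

*One divisor.* Let $\ell$ be a charge in $P_3$, and put $v=\ell\mathbf 1_{T'}$. If $v=0$, then $|\ell|=4$, and (M3) gives $|\omega^+\cdot\ell|\ge1$.

Suppose $v\ne0$. Since $\sum\ell_j=0$ and $|\ell-v|\le4$, we have $\tilde\ell\cdot\mathsf A\tilde v=-\beta|v|_2^2$ and $|\tilde\ell|_2,|\tilde v|_2\le5|v|_2$. By (12), $|\partial_v\chi_\ell|\ge|\beta||v|_2^2/2$. Lemma 8 and (12) give
$$\mathbb P\big(|\omega^+\cdot\ell|<\gamma\mid\mathcal C'\big)\le C|\ell|\gamma B.\tag{14}$$

*One block.* Fix a block $(k,d)$ of $P_3$. A charge in it that is resonant for some child has $|\ell|\le|k|+4$ and $|E|\le|k|+5$. After cancelling conjugate pairs, at most four legs remain. If four remain, the smallest has size at most $x_4^*\le\Lambda$. Lemma 1 bounds the sizes of the others by $C(\Lambda+N_+|k|)^2$.

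So there are at most $C(\Lambda+N_+|k|)^8$ such charges. By (14), the block contains a resonant term with conditional probability at most $C(\Lambda+N_+|k|)^9\gamma B$.

*The fractional moment.* Let $m_{k,d}$ be the maximum, over the children in $\mathcal C'$, of the block norm $[P]_{k,d}$ for $w=V$ and $\sigma=\sigma_n$. These numbers are not random. By Lemma 6(a), $\sum m_{k,d}^s\lessapprox\rho^{11s/5}$. Hence, at $\sigma_n-h_+$,
$$\mathbb E\big(\|P_3^{\rm res}\|_V^s\mid\mathcal C'\big)\le C\gamma B\sum_{k,d}e^{-sh_+|k|}(\Lambda+N_+|k|)^9m_{k,d}^s\lessapprox\rho^{11s/5}\gamma B.$$
Since $180s=2$, Markov's inequality shows that (13) fails with conditional probability $\lessapprox\gamma B\delta^{-2}$. Averaging over $\mathcal C'$ with Lemma 8 gives a probability $\lessapprox(\gamma/\rho')\delta^{-2}=\delta^2$. Now apply (2). ∎

## 6. Proof of Theorem A

Let $\mathcal G$ be the set of $\xi$ whose cells are good at every level. It is Borel. By Proposition 9,
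$$\mathbb P(\mathcal G)\ge1-2\delta_0\ge1-\varepsilon^c.$$
Fix $\xi\in\mathcal G$. Let $\zeta_n(\theta)$ have coordinates $\sqrt{\xi_j}e^{-i\theta_j}$ on $T_n$ and zero elsewhere. Put $U_n=\Psi_n\circ\zeta_n$.

**Convergence.** The map $\Psi_n$ takes values in the domain of level zero, so it is bounded independently of $n$. By Cauchy's estimate, $d\Psi_n$ is uniformly bounded on $\mathcal D_{1/2}$, from the scaled norm to the norm of $\mathcal X$.

By (3) and the bound on $X_S$, the points $\Phi_{n+1}(\zeta_{n+1}(\theta))$ and $\zeta_n(\theta)$ are at scaled distance at most $2\Lambda_n^{-1/2}$ at level $n$. Hence
$$\|U_{n+1}-U_n\|_{\mathcal X}\le C\Lambda_n^{-1/2}.$$
So $U_n$ converges uniformly to a continuous map $U=U_\xi$. Summing (8) gives the coordinate estimate in the theorem. By (9), $\omega^{(n)}$ converges to some $\omega$ with $|\omega_j-j^2|\le\varepsilon$.

**Invariance.** Put $u^n(t)=U_n(\theta+\omega^{(n)}t)$. The curve $\zeta_n(\theta+\omega^{(n)}t)$ is an orbit of $D$. Since $\Psi_n$ is a symplectic local diffeomorphism,
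$$\dot u^n-X_H(u^n)=-d\Psi_n\,X_{Z+P}.$$
By Lemma 4 and (5), the right side has norm $\lessapprox\rho_n/\delta_n$, so it tends to zero. The map $X_H:\mathcal X\to\ell^1$ is continuous. Passing to the limit in the integrated equation shows that $U(\theta+\omega t)$ solves (NLS).

**Injectivity.** Fix $n$. The points $\Phi_{n+1}\circ\dots\circ\Phi_m(\zeta_m(\theta))$, $m>n$, lie in the compact set $\mathcal K$. Let $y_n(\theta)$ be a limit point. By (3) it lies in the domain of $\Psi_n$, and $\Psi_n(y_n(\theta))=U(\theta)$. By (8),
$$|y_n(\theta)_j-\sqrt{\xi_j}e^{-i\theta_j}|\le\delta_nA_j.$$
If $U(\theta)=U(\theta')$, then $y_n(\theta)=y_n(\theta')$ for every $n$. Letting $n\to\infty$ gives $\theta=\theta'$ in $\mathbb T^\Sigma$.

**Rational independence.** Almost surely, $\Sigma$ is the set of indices whose factors have densities. Suppose it is infinite, and fix a nonzero integer vector $\ell$ with finite support in $\Sigma$.

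The vectors $\tilde v$, with $v$ finitely supported in $\Sigma$, are dense in $\ell^2(\Sigma\cup\{*\})$. Choose $\tilde v$ within $|\tilde\ell|_2/10$ of $(-\ell,\sum\ell_j)$. By (12), $|\partial_v\chi_\ell|\ge|\beta|/2$ whenever $\operatorname{supp}v\subset T'$.

If $\xi\in\mathcal G$ and $\omega\cdot\ell=0$, then (9) and (12) give $|\chi_\ell(\xi)|\le2|\ell|\gamma_n$ at every level. By Lemma 8, this event has probability at most
$$\mathbb P(\operatorname{supp}v\not\subset T_n')+C_{\ell,v}N_{n+1}\delta_n^4,$$
which tends to zero. There are countably many $\ell$, so the proof is complete. ∎

## 7. Proof of Theorem B

Let $\mathbb G$ be the law of $u(0)$ on $\mathcal X$. Put
$$a_j=\alpha\langle j\rangle^{-\nu},\qquad L=\log(1/\alpha),\qquad p=\nu-\tfrac14,\qquad\varepsilon=L\alpha.$$
Then $A_j^2/a_j^2=L^2\langle j\rangle^{1/2}$, and $L\le N_0$ for small $\alpha$.

The sequence $\xi(u)=(|u_j|^2)$ lies outside $\mathcal Q$ with probability at most $\sum_je^{-L^2\langle j\rangle^{1/2}}\le\alpha$. Conditioned on $\mathcal Q$, its law $\mathbb P$ is regular. It remains to show that the maps $\Psi_n$ lose little Gaussian measure.

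We will twice use the following fact. If continuous maps $Y_m$ converge uniformly to $Y$ on a compact set $\mathcal B$, then
$$\mathbb G(Y\mathcal B)\ge\limsup_m\mathbb G(Y_m\mathcal B).\tag{15}$$
Indeed, every neighbourhood of the compact set $Y\mathcal B$ contains $Y_m\mathcal B$ for large $m$.

**Lemma 10.** *Fix a good $n$-cell. Let $\mathcal B$ be a compact set of real points of $\mathcal D_{\sigma_n}$ with $|u_j|\le\frac32A_j$ for all $j$. Then $\mathbb G(\Phi_n\mathcal B)\ge e^{-\delta_n}\mathbb G(\mathcal B)$.*

*Proof.* Let $\pi_J$ be the projection onto the modes $|j|\le J$, where $J\ge N$. Let $\Phi^J$ be the time-one map of $S\circ\pi_J$. Its vector field $\pi_JX_S\pi_J$ obeys the bounds of Lemma 4, so its trajectories from $\mathcal B$ stay in $\mathcal K\cap\mathcal D_{\sigma_n+h_n}$. Since $\pi_J$ tends to the identity uniformly on $\mathcal K$, Gronwall's lemma gives $\Phi^J\to\Phi_n$ uniformly on $\mathcal B$.

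The map $\Phi^J$ preserves Lebesgue measure in the modes $|j|\le J$ and fixes the others. By (15), it suffices to show that $\sum_{|j|\le J}|u_j|^2/a_j^2$ changes at a rate at most $\delta$. This rate is the series $S$, evaluated at $\pi_Ju$, with each coefficient multiplied by $i\Theta(\ell)$, where
$$\Theta(\ell)=\sum_j\ell_ja_j^{-2}.$$

Write $\ell\ne0$, without cancellation, as a sum of signed unit vectors at sites with $\langle j_1\rangle\ge\langle j_2\rangle\ge\cdots$. Put $\lambda=\sum_{i\ge3}\langle j_i\rangle$.

* If the first two signs are opposite, then $|j_1-j_2|\le\lambda$, so $|\Theta|\le C\lambda\langle j_1\rangle^{-1}a_{j_1}^{-2}$. Also $\langle j_1\rangle\le4\lambda^2(1+|E|)$ by Lemma 1.
* If they agree, then $|\Theta|\le(2+\lambda)a_{j_1}^{-2}$ and $j_1^2\le|E|+\lambda^2$.

In both cases $|\Theta|\le C\lambda^3(1+|E|)\langle j_1\rangle^{-2}a_{j_1}^{-2}$. We have $\lambda\le\langle j_3\rangle\deg\mathfrak m$, and momentum conservation gives $\langle j_1\rangle\le\langle j_2\rangle\deg\mathfrak m$. Therefore
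$$\frac{|\Theta|}{1+|E|}\le CL^2(\deg\mathfrak m)^{p+3}\,\frac{\langle j_3\rangle^3}{\langle j_1\rangle^{3/2}A_{j_1}A_{j_2}}.$$

Multiply this by $\prod|z_{x_i}|$ and sum over a block $(k,d)$. Each of $j_1,j_2,j_3$ either lies in $T$ or occupies one of the $d$ leg positions. This gives at most $(d+1)^3$ cases, which we estimate as follows.

* For a site in $T$, use $A_j^{-1}\le\rho^{-1/2}$ and $\langle j\rangle\le N$.
* If $j_2$ is a leg, it is determined by the others by (M1). It contributes $|u_{j_2}|/A_{j_2}\le2\le r/\sqrt\rho$.
* If $j_1$ is a leg, its sum is at most $C\sum\langle j\rangle^{-3/2}\le Cr/\sqrt\rho$.
* If $j_3$ is a leg, its sum is at most $\sum\langle x\rangle^3|z_x|\le CN^4r$, by (1).
* Each other leg contributes at most $r$.

The total is at most $CL^2N^4(\deg\mathfrak m)^{p+6}r^d/\rho$. Summing over the blocks, the rate is $\lessapprox\|\widehat S\|_W/\rho$. By (6) and (2), it is at most $\delta$. ∎

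Different cells use different maps, so we must also rule out overlaps between their images.

Call $\xi$ *marginal* if, for some $n\ge1$, some $\xi_j$ is within $\rho_n\delta_n$ of a positive endpoint of $\Pi_n$. At level $n$ only indices with $\langle j\rangle\le2N$ matter. Each such endpoint is the right endpoint of an interval $J$ of length at least $\rho/(2\Lambda)$. By monotonicity, the density near it is at most $4\Lambda\mathbb P(\xi_j\in J)/\rho$. So level $n$ contributes a probability at most $CN\Lambda\delta$, and the total over $n\ge1$ is at most $\delta_0$.

By Section 6 and inner regularity, there is a compact set $\mathcal G'\subset\mathcal G$ with $\mathbb P(\mathcal G')\ge1-4\delta_0$ whose points are not marginal, have full support, and have rationally independent frequencies. The set $\mathcal B=\{u:\xi(u)\in\mathcal G'\}$ is compact in $\mathcal X$. For each $n$, the $n$-cell of $\xi(u)$ is locally constant on $\mathcal B$.

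Define $Y_n(u)=\Psi_n(u)$, using the map attached to the $n$-cell of $\xi(u)$. By (1), the point $u=(\sqrt{\xi_j}e^{-i\theta_j})$ is within scaled distance $\Lambda_n^{-1/2}$ of $\zeta_n(\theta)$. So $Y_n$ is well defined and continuous, and it converges uniformly on $\mathcal B$ to $Y(u)=U_\xi(\theta)$.

Each $Y_n$ is injective. To see this, suppose that $Y_n(u)=Y_n(u')$ and that $\xi(u),\xi(u')$ share an $(m-1)$-cell, where $1\le m\le n$. This holds for $m=1$. Cancel the common injective map $\Psi_{m-1}$. By (7),
$$|\xi(u)-\xi(u')|_\infty\le2\sum_{i\ge m}\rho_i\delta_i/4\le\rho_m\delta_m.$$
Neither point is marginal, so they share an $m$-cell. By induction they share an $n$-cell, and then $u=u'$.

Apply Lemma 10 successively to $\Phi_n,\dots,\Phi_0$ on the part of $\mathcal B$ over each $n$-cell. Its hypotheses persist by (8). The images of the different parts are disjoint, so $\mathbb G(Y_n\mathcal B)\ge e^{-2\delta_0}\mathbb G(\mathcal B)$. By (15), and since $\delta_0=(L\alpha)^{1/1000}$,
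$$\mathbb G(Y\mathcal B)\ge e^{-2\delta_0}(1-\alpha)(1-4\delta_0)\ge1-\alpha^c.$$

Every point of $Y\mathcal B$ lies on a torus $U_\xi(\mathbb T^{\mathbb Z})$ with rationally independent frequencies. Its orbit is almost periodic, and is dense in the torus by Kronecker's theorem. Finally, (8) shows that $|u_j|$ varies on this torus by at most $2\delta_0A_j\le\alpha^{1+c}\langle j\rangle^{1/4-\nu}$. ∎
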